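\documentclass[10pt,a4paper,english]{smfart}
\usepackage[english]{babel}
\usepackage{smfthm}
\usepackage{amssymb,mathtools,enumitem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gmot}{\mathrm{G}_{\mathrm{mot}}}
\numberwithin{equation}{section}

\title{On the motivic Mumford--Tate conjecture for hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Andr\'e motive of a hyperk\"ahler variety with second Betti number at least $7$ is abelian, whatever its dimension and deformation type. Hence the motivic Mumford--Tate conjecture holds in every degree for such a variety and its powers, and all their Hodge classes are absolute Hodge. This extends theorems of Floccari, Soldatenkov and Floccari--Fu--Zhang on the four known deformation types.
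\end{abstract}

\maketitle

\section{Introduction}
\setcounter{subsection}{-1}
\subsection{}
Let $X$ be a smooth projective variety over a finitely generated field $K\subset\C$. Three algebraic groups act on its total cohomology: the Mumford--Tate group $\MT(X)$, the identity component $\mathcal{G}_\ell(X)^0$ of the Zariski closure of the $\ell$-adic Galois image, and the motivic Galois group $\Gmot(X_{\bar K})$ of Andr\'e \cite{And96b}. The third contains the other two. The Mumford--Tate conjecture says that the first two agree over $\Q_\ell$. Its motivic form says that all three agree, so that the Hodge and Tate classes on the powers of $X$ are spanned by motivated classes.

For a hyperk\"ahler variety with $b_2>3$, Floccari \cite{Flo22} showed that, in even degree, the motivic Galois group is the direct product of the Mumford--Tate group with a group $P(X)$. He proved that $P(X)$ is finite for the $\mathrm{K3}^{[m]}$ and $\mathrm{OG}10$-types, and deduced the Mumford--Tate conjecture for them. The Mumford--Tate conjecture is now a theorem of Ito and Zou for all hyperk\"ahler varieties \cite{IZ26}, but their proof does not determine the motivic Galois group.

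\subsection{Results}
We determine this group in a range which contains all known examples.

\begin{theo}\label{main}
Let $X$ be a hyperk\"ahler variety over $K$ with $b_2(X)\geq 7$. Then the Andr\'e motive of $X_\C$ is abelian, and for every prime $\ell$ we have
\[
\MT(X)=\Gmot(X_{\bar K})\quad\text{and}\quad \mathcal{G}_\ell(X)^0=\Gmot(X_{\bar K})\otimes\Q_\ell .
\]
Thus $P(X)$ is trivial, and the motivic Mumford--Tate conjecture holds in every degree for all powers of $X$. More generally, this is true whenever $H^2(X(\C),\Q)$ contains a plane which is totally isotropic for the Beauville--Bogomolov form.
\end{theo}

\begin{coro}\label{abs}
On a product of complex abelian varieties and hyperk\"ahler varieties with $b_2\geq7$, every Hodge class is motivated, and hence absolute Hodge.
\end{coro}

One expects Theorem \ref{main} to hold with no condition on $H^2$. We do not reach the cases $b_2\leq 4$, nor those with $b_2=5,6$ in which the form has Witt index one. We need one isotropic vector to produce a Lagrangian fibration, and a second one to let this fibration degenerate.

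\subsection{Overview of the contents}
After a deformation, $X$ has a Lagrangian fibration, and the decomposition theorem cuts its motive into pieces indexed by subvarieties of the base, the supports. The proof has two halves.

The first half treats the piece with full support, for a symplectic variety $Y$ which may be singular (Theorem \ref{full}). Certain small deformations of $Y$ are also fibres of a fixed maximal degeneration. On them the Lagrangian fibration survives as an almost holomorphic map. We show in \S\textbf{\ref{sec:loc}} that this map nearly factors through the special fibre of a semistable model. In \S\textbf{\ref{sec:full}} we deduce that the motivic Galois group acts locally over the base. Its action on the piece with full support can then be read off from the first cohomology of a torus. The motivic language is recalled in \S\textbf{\ref{sec:mot}}.

The second half shows that every piece of $X$ occurs in the full support pieces of other symplectic varieties. A support carries an abelian scheme and a local system with finite monodromy. In \S\textbf{\ref{sec:supp}} we bound the local monodromy eigenvalues, and give a criterion for the abelian scheme to have a symplectic compactification over a finite cover of the support. In \S\textbf{\ref{sec:comm}} we show that certain inertia groups commute. This provides enough such covers to conclude, in \S\textbf{\ref{sec:proof}}.

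\subsection{Related works}
The motive in degree $2$ was treated by Andr\'e \cite{And96a}. For the four known deformation types, Theorem \ref{main} is due to Soldatenkov \cite{Sol22} and Floccari--Fu--Zhang \cite{FFZ21}, who deform to explicit examples. We use Soldatenkov's theorem that abelianity is deformation invariant. For the $\ell$-adic statement we use the theorem of Ito--Zou, which builds on work of Tang--Zou \cite{TZ26}. Lagrangian fibrations exist by the hyperk\"ahler SYZ conjecture, recently proved in the preprints \cite{EM26} and \cite{OAI26}.

Several ideas are borrowed. Kontsevich and Soibelman \cite{KS06} proposed that a torus fibration should become a non-archimedean retraction in the limit; for hyperk\"ahler manifolds see \cite{OO21,EM26}. The use of monodromy to bring distant periods together is Verbitsky's \cite{Ver15}. Proposition \ref{support} is an explicit form of Ng\^o's support theorem \cite{Ngo10}, which de Cataldo--Kim--Schnell \cite{dCKS26} established for all Lagrangian fibrations. Lemma \ref{eigen} was suggested by the symplectic hard Lefschetz theorem of \cite{Sch23}. Section \textbf{\ref{sec:comm}} is modelled on the $2$-complements in coregularity zero of Figueroa--Filipazzi--Moraga--Peng \cite{FFMP}.

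\subsection{Notation and conventions}
Hyperk\"ahler varieties are smooth and projective, and from now on we work over $\C$. Cohomology has rational coefficients unless stated otherwise. We write $(x,y)$ for the Beauville--Bogomolov form and $x^2=(x,x)$. In estimates, $C$ is a positive constant which may change from line to line, and $a\asymp b$ means $C^{-1}a\leq b\leq Ca$.

\section{Motives}\label{sec:mot}
\setcounter{subsection}{-1}
\subsection{}
We use Nori's tannakian category of mixed motives. Its objects have a weight filtration, and the pure ones are Andr\'e motives \cite{Ara13}, \cite[\S10.2]{HM17}. Over a base, Nori motives form an $\infty$-categorical six functor formalism, with a conservative and $t$-exact Betti realization \cite{IM24,Ter24,Tub25}. In particular, intermediate extensions, perverse filtrations and decompositions by supports are motivic.

Let $\sP$ be the subgroup of Nori's motivic Galois group which acts trivially on all motives whose weight graded pieces are abelian. By tannakian duality, a pure motive is abelian if and only if $\sP$ acts trivially on it. The group $\sP$ acts trivially on $H^1$ of any variety.

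\subsection{Nearby cycles}\label{nearby}
Let $\cV$ be projective over a smooth curve, let $t$ be a local parameter at a point, and let $i$ and $j$ be the inclusions of the fibre $E=\{t=0\}$ and of its complement. The functor $\Psi=i^*j_*(-\otimes t^*\mathcal{L}og)$ is lax monoidal, commutes with proper direct images, and realizes to the unipotent nearby cycles; see \cite[Ch.~3]{Ayo07}.

Suppose that $\cV$ is semistable, and let $r\colon V\to E$ be Clemens' retraction of a nearby fibre \cite{Cle77}. Its fibres are connected. If $E'$ is a union of components of $E$, then $r^{-1}(E')$ lies in any given neighbourhood of $E'$ once $V$ is close enough to $E$, and $R\Gamma(E',\Psi\Q)$ realizes to $R\Gamma(r^{-1}(E'),\Q)$. Hence each $g\in\sP(\C)$ acts on the diagram of complexes $E'\mapsto R\Gamma(r^{-1}(E'),\C)$, and respects cup products on cohomology.

\begin{lemm}\label{H1}
The group $\sP$ acts trivially on $H^1(r^{-1}(E'))$.
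\end{lemm}
\begin{proof}
The cone of $\Q_E\to\Psi\Q$ lies in degrees $\geq1$. So the cokernel of $H^1(E')\to H^1(E',\Psi\Q)$ embeds in the sum of finitely many stalks of $R^1\Psi\Q$. These stalks are sums of copies of $\Q(-1)$.
\end{proof}

\subsection{Abelian schemes}\label{MA}
Let $Z$ be a projective variety, $\pi\colon A\to Z^\circ$ an abelian scheme over a smooth dense open subset, and $L$ a local system with finite monodromy on $Z^\circ$, viewed as an Artin motive. Put
\[
M(A,L)=\bigoplus_{i,j} IH^i(Z,L\otimes R^j\pi_*\Q),\qquad M(A)=M(A,\Q).
\]
These are sums of pure motives. They are invariant under isogenies and multiplicative in products. For a finite surjection $\nu\colon Z'\to Z$ we have $M(A_{Z'})=M(A,\nu_*\Q)$, which contains $M(A)$.

\section{Almost holomorphic maps and semistable models}\label{sec:loc}
\setcounter{subsection}{-1}
\subsection{}\label{setup}
Let $\cV\subset\PP^R\times S$ be a smooth family of connected projective varieties of dimension $N\geq2$ over a smooth curve, and let $t$ be a local parameter at a point at infinity of $S$. Let $k$ run through an unbounded set of positive integers, and let $V_k$ be the fibre over a point $t_k$ with $-\log|t_k|\asymp k$.

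We assume that the $V_k$ also converge to a compact K\"ahler manifold $(V_0,\kappa_0)$. That is, we are given diffeomorphisms $V_k\cong V_0$ and K\"ahler forms $\kappa_k$ such that the complex structures and the $\kappa_k$ converge in $C^\infty$. So $V_k$ has two metrics. \emph{Norms, lengths and areas refer to $\kappa_k$. The distance $d$, balls, volumes and degrees refer to the Fubini--Study form $\omega$ of $\PP^R$.}

Let $f_k\colon V_k\to\PP^{R'}$ be smooth maps, and let $\omega'$ be the Fubini--Study form of the target. We assume the following, with constants independent of $k$.
\begin{enumerate}[label=(\alph*)]
\item We have $|df_k|\leq C$ and $|\bar\partial f_k|\leq C/k$.
\item Every algebraic curve $\Sigma\subset V_k$ satisfies $\int_\Sigma f_k^*\omega'=0$ and $\Area(\Sigma)\leq Ck\deg\Sigma$.
\item There are smooth functions $\varphi_k\geq0$ such that $\{\varphi_k\leq Ck\}$ has volume at least $e^{-Ck}$ and such that, on every curve,
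\[
\theta_k+dd^c\varphi_k=a_kf_k^*\omega'+\tfrac1k\kappa_k'+d\gamma_k .
\]
Here $0\leq\theta_k\leq C\omega$, the numbers $a_k$ satisfy $|a_k|\leq Ck$, and $|\kappa_k'-\kappa_k|\to0$, $|\gamma_k|\leq C$.
\end{enumerate}

\begin{theo}\label{loc}
Let $\varepsilon>0$. There are a semistable model of a finite base change of $\cV$, with retraction $r\colon V\to E$, and a homeomorphism $V\cong V_k$ for some $k$, which induces a parallel transport on cohomology, such that $f_k(r^{-1}(E_i))$ has diameter at most $\varepsilon$ for every component $E_i$ of $E$.
\end{theo}

We need three lemmas. For the \L ojasiewicz inequality, Hardt's triviality theorem and the curve selection lemma we refer to \cite{BCR98}. Throughout, $k$ is large and $\phi$ is a smooth real function on $\PP^{R'}$.

\subsection{Estimates on curves}
Let $\Sigma$ be the normalization of a curve of bounded degree in $V_k$, and let $\Pi=(\rho_1,\rho_2)\times S^1$ be a conformal cylinder in $\Sigma$, possibly infinite. Denote by $l(\rho)$ the length of $\{\rho\}\times S^1$, by $l_f(\rho)$ the length of its image under $f_k$, and by $\bar\phi(\rho)$ the mean of $\phi\circ f_k$ on it.

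\begin{lemm}\label{cyl}
We have $\int l_f^2\,d\rho\leq C/k$,
\[
\int l\,d\rho\leq C\min\Bigl\{1+\Area\Pi,\ \sqrt{(\rho_2-\rho_1)\Area\Pi}\Bigr\},
\quad
\int|\bar\phi'|\,d\rho\leq\frac Ck\Bigl(1+\int l\,d\rho\Bigr).
\]
\end{lemm}
\begin{proof}
By (b), $\partial f_k$ and $\bar\partial f_k$ have the same $L^2$-norm on $\Sigma$. So (a) and (b) give $\int_\Sigma|df_k|^2\leq C/k$, and the first inequality follows.

The square root bound is the Cauchy--Schwarz inequality. For the other, cut $\Pi$ into at most $1+\Area(\Pi)/\varepsilon_0$ cylinders of area at most $\varepsilon_0$. For small $\varepsilon_0$, the length $l$ decays exponentially with the distance from the ends of each of them \cite[Lemma 4.7.3]{MS12}, uniformly in $k$. So each contributes at most $C$.

Finally, let $J$ be the complex structure of $\PP^{R'}$. Up to an error $Cl(\rho)/k$, the derivative $\bar\phi'(\rho)$ is a fixed multiple of the integral of $d\phi\circ J$ over the image loop. The integral of a smooth $1$-form over a loop of length $l_f$ is $O(l_f^2)$.
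\end{proof}

Let $\Phi$ be a rational function of bounded degree on $\Sigma$. Removing the critical level sets of $\log|\Phi|$ leaves a bounded number of cylinders. So the lemma also applies to the level sets of $\rho=\log|\Phi|$.

\begin{lemm}\label{depth}
For each $\varepsilon>0$ there is an $M$ such that, for large $k$, the inequality $d(x,x')\leq e^{-Mk}$ implies $|\phi f_k(x)-\phi f_k(x')|\leq\varepsilon$.
\end{lemm}
\begin{proof}
Put $\delta=e^{-C_1k}$ with $C_1$ large. By \L ojasiewicz, the balls of radius $\delta$ in $V_k$ are nearly Euclidean. By (b) we have $\int\kappa_k\wedge\omega^{N-1}\leq Ck$. By (c) and Fubini there is a point $y$ with $\varphi_k(y)\leq Ck$ such that the mean of $\mathrm{tr}_\omega\kappa_k$ on $B(y,\delta)$ is at most $e^{Ck}$, with $C$ independent of $C_1$. Apply the $\varepsilon$-regularity theorem for harmonic maps \cite{Sch84} to the identity $(V_k,\omega)\to(V_k,\kappa_k)$. It gives
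\begin{equation}\label{good}
\kappa_k\leq C\delta^{-2}\omega\quad\text{on }B(y,\delta/2).
\end{equation}
With (a), this proves the lemma if $d(x,y)\leq\delta/4$. We now fix $C_1$.

If $d(x,y)\geq\delta/4$, choose a smooth curve $\Sigma\subset V_k$ through $x,x',y$, cut out by $N-1$ cubics. Such a curve exists for each triple with $d(x,y)\geq\delta/4$ and $d(x,x')\leq\delta/8$, even if $x'$ is a tangent direction at $x$, and these triples form a compact semialgebraic set. So by \L ojasiewicz we may take $\Sigma$ at distance at least $e^{-Ck}$ from the singular complete intersections. For the same reason, $\Sigma$ is then a nearly flat disc in each ball of radius $e^{-Ck}$ centred on it, and every rational function $\Phi$ of bounded degree on $\Sigma$ satisfies, after scaling,
\begin{equation}\label{green}
\Bigl|\log|\Phi|-\sum_{p}\ord_p(\Phi)\log d(\cdot,p)\Bigr|\leq Ck .
\end{equation}
By Riemann--Roch there is such a $\Phi\neq0$ which vanishes at $x$ and has its only pole at $y$. Put $G=-\log|\Phi|$, and integrate $G$ against the identity in (c).

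We have $\int|G|\theta_k\leq Ck$ by \eqref{green}. Since $\varphi_k\geq0$, we have $\int G\,dd^c\varphi_k\leq\deg(\Phi)\varphi_k(y)\leq Ck$. For a $2$-form $\beta$ of total integral zero, $\int G\beta=\int_{\mathbb R}d\rho\int_{G>\rho}\beta$. So Stokes' theorem and Lemma \ref{cyl} give $|\int G\,d\gamma_k|\leq Ck$. Next, $\int_{G>\rho}f_k^*\omega'$ is $O(1/k)$. Capping off the boundary shows that it is within $Cl_f^2$ of an integer, so it is $O(l_f^2)$. Hence $|a_k\int Gf_k^*\omega'|\leq C$. Altogether,
\[
\int_\Sigma G\,\kappa_k'\leq Ck^2 .
\]
By (b), \eqref{good} and \eqref{green}, the negative part of $G$ contributes $O(k^2)$. Therefore $\int\max(G,0)\,\kappa_k\leq Ck^2$.

For large $M$ we have $G\geq Mk/4$ on the disc of radius $e^{-Mk/2}$ around $x$ in $\Sigma$. So this disc has area at most $Ck/M$. By Lemma \ref{cyl} we may shrink it by a factor at most $2$ so that the image of its boundary has length $o(1)$. Removing either $x$ or $x'$ from it leaves a cylinder. Lemma \ref{cyl} now gives $|\phi f_k(x)-\phi f_k(x')|\leq C/M+o(1)$.
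\end{proof}

\subsection{Control by polynomials}
Let $\mathbf R$ be the ring of sequences $(c_k)$ of complex numbers with $|c_k|\leq e^{Ck}$ for some $C$. Consider closed subvarieties $W_k$ of $V_k\cap\C^R$, of bounded degree and pure dimension $n$, on which each coordinate satisfies a monic equation over $\mathbf R[z_1,\dots,z_n]$. Let $p\colon W_k\to\C^n$ be the projection, which is finite.

Let $\mathcal Q\subset\mathbf R[z_1,\dots,z_n]$ be a finite set. A sequence of paths in $\C^n$, defined for infinitely many $k$, is \emph{$\mathcal Q$-quiet} if the $k$-th path lies in $\{|z|\leq e^k\}$ and if, for each $Q\in\mathcal Q$, the oscillation of $|Q_k|^{1/k}$ along it tends to $0$.

\begin{lemm}\label{quiet}
For each $\varepsilon>0$ there is a finite set $\mathcal Q$ with the following property. If a sequence of paths in $W_k$ has $\mathcal Q$-quiet projection, then their images under $f_k$ have diameter at most $\varepsilon$ for large $k$.
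\end{lemm}
\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Put
\[
u(z)=\sum_{p(w)=z}\phi f_k(w),
\]
with multiplicities. Finitely many such functions determine the multiset $f_k(p^{-1}(z))$ to any given accuracy, and paths are connected. So it suffices to find $\mathcal Q$ such that $u$ oscillates by at most $C\varepsilon$ along quiet paths. In this proof, $C$ does not depend on $\varepsilon$ or on the parameters $M$ and $\mu$ below.

\emph{Step 1.} The roots of a monic polynomial are H\"older continuous in its coefficients. So by Lemma \ref{depth} there is $\delta=e^{-Mk}$, with $M\geq3$, such that
\begin{equation}\label{cont}
|u(z)-u(\tilde z)|\leq\varepsilon\quad\text{if }|z-\tilde z|\leq\delta\text{ and }|z|\leq e^{3k}.
\end{equation}
By (b) we can write $p_*\kappa_k=k\,dd^c\psi$, where $\psi$ is plurisubharmonic, $\psi\leq C\log(2+|z|)$ and $\sup_{|z|\leq1}\psi=0$. Let $\psi_\delta(z)$ be the mean of $\psi$ on $B(z,\delta)$.

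Put $\eta=\varepsilon^2$. Let $x,y$ be points of norm at most $e^{2k}$ on a vertical line, that is, one parallel to the $z_n$-axis. Let $D_x,D_y$ be the discs of radius $2|x-y|e^{-\eta k}$ around them in this line. Apply Lemma \ref{cyl} to $\Phi=(z_n-x_n)/(z_n-y_n)$ on the preimage of the line. Use the square root bound where $|\log|\Phi||\leq\eta k$, and the other bound elsewhere. Then average over the translations of size at most $\delta$. With \eqref{cont} we obtain
\begin{equation}\label{two}
|u(x)-u(y)|\leq C\varepsilon+C\int_{D_x\cup D_y}dd^c\psi_\delta .
\end{equation}

\emph{Step 2.} We use Demailly's approximation \cite{Dem92}. Fix an integer $\mu$, and let $(P_i)$ be an orthonormal basis of the entire functions which are square integrable against $e^{-2\mu\psi}(1+|z|^2)^{-n-1}$. They are polynomials whose degrees and coefficients are bounded independently of $k$. For $|z|\leq 2e^{3k}$ and large $k$, the Ohsawa--Takegoshi theorem and the mean value inequality give
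\[
\psi(z)-\frac{Ck}{\mu}\leq\frac1\mu\log\max_i|P_i(z)|\leq\sup_{B(z,\delta)}\psi+\frac{CMk}{\mu}.
\]
Take suprema over balls of radius $\delta$. Since $\psi$ has logarithmic growth, its supremum on $B(z,2\delta)$ exceeds $\psi_\delta(z)$ by at most $C$. The supremum of $|P_i|$ on $B(z,\delta)$ is comparable to $\max_\alpha\delta^{|\alpha|}|\partial^\alpha P_i(z)|$. Calling these scaled derivatives $Q_j$, we get
\begin{equation}\label{dem}
\Bigl|\psi_\delta-\frac1\mu\log\max_j|Q_j|\Bigr|\leq\frac{CMk}{\mu}\quad\text{on }\{|z|\leq e^{3k}\}.
\end{equation}
On this set $\psi_\delta\geq-CMk$. So \eqref{dem} survives if we add $e^{-M'k}z_n^b$ to each $Q_j$, with $b>\deg Q_j$ and $M'$ large. Then $z_n\prod Q_j$ is, up to a unit of $\mathbf R$, a polynomial $P\in\mathbf R[z]$ which is monic in $z_n$.

Suppose that $P$ has no zero on a vertical disc of radius $\rho$. By \eqref{dem}, $\psi_\delta$ oscillates by at most $CMk/\mu$ on the concentric disc of radius $\rho/2$. By Jensen's formula, the concentric disc of radius $\rho e^{-\eta k/2}$ has mass at most $CM/(\mu\eta)$. We choose $\mu\geq M/(\eta\varepsilon)$. Then \eqref{two} gives the following.
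\begin{enumerate}[label=$(*)$]
\item If $x$ and $y$ are at distance at least $|x-y|e^{-\eta k/3}$ from the zeros of $P$ on their vertical line, then $|u(x)-u(y)|\leq C\varepsilon$.
\end{enumerate}

\emph{Step 3.} Write $z=(z',z_n)$. Let $\mathcal S\subset\mathbf R$ consist of $0$ and of the sequences $je^{l\eta k/10}$, for integers $1\leq j\leq\deg P+1$ and $|l|\leq10(M+1)/\eta$. The induction hypothesis applies to
\[
W_k'=W_k\cap\Bigl\{\prod_{c\in\mathcal S}P(z',z_n-c)=0\Bigr\}
\]
and yields a set $\mathcal Q'\subset\mathbf R[z']$. Let $g_i$ be the roots of $P(z',\cdot)$. The functions $z_n-g_i$ and $g_i+c-g_j$, for $c\in\mathcal S$, satisfy monic equations over $\mathbf R[z]$. Let $\mathcal Q$ consist of $\mathcal Q'$ and of the coefficients of these equations.

Consider a $\mathcal Q$-quiet sequence of paths $x=(z',z_n)$, and choose the $g_i$ continuously along them. We may pass to a subsequence. The Newton polygon determines the absolute values of the roots of a polynomial up to bounded factors. So we may assume that all the functions $|z_n-g_i|^{1/k}$ and $|g_i+c-g_j|^{1/k}$ converge uniformly to constants. Let $\rho=\lim|z_n-g_1|^{1/k}$ be the least limit of the first kind. As $0$ is a root, $\rho\leq e$.

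If $\rho<e^{-M}$, put $c=0$. Otherwise choose $l$ with $e^{l\eta/10}\leq\rho<e^{(l+1)\eta/10}$. Then choose $c=je^{l\eta k/10}$ so that, at the start of the path, $g_1+c$ is at distance at least $\frac12e^{l\eta k/10}$ from all the roots. Put $y=(z',g_1+c)$. By \eqref{cont} in the first case and by $(*)$ in the second, $|u(x)-u(y)|\leq C\varepsilon$ along the whole path. Finally, $u(y)$ is the sum of the values of $\phi f_k$ on a bounded number of continuous lifts of $y$. These lifts lie in $W_k'$, so $u(y)$ oscillates by at most $C\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Choose coordinates such that $z=(z_0,\dots,z_N)$ has no zero on the closure of $\cV$ near $t=0$. Apply Lemma \ref{quiet}, with $\varepsilon/2$, to $V_k$ in each chart $z_i\neq0$. Homogenize the resulting polynomials, add $z_0,\dots,z_N$ to the list, and rescale. We obtain forms $Q_{j,k}$ of fixed degrees such that the functions $q_j=|Q_{j,k}|/|z|^{\deg Q_j}$ are at most $1$. Arguing by contradiction, we find $\delta>0$ with the following property: for large $k$, a path in $V_k$ on which each $q_j^{1/k}$ oscillates by at most $\delta$ has image of diameter at most $\varepsilon$.

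Fix a large integer $b$. Regard $t$ and the coefficients of the $Q_j$ as parameters. Apply Hardt's theorem to the fibres of $\cV$ together with their subsets $\{q_j^b\leq|t|^l\}$, for $1\leq l\leq b^2$. Some connected semialgebraic set of parameters, over which this configuration is trivial, contains infinitely many of our $(t_k,Q_k)$. By curve selection it contains a Nash arc along which $t\to0$. This arc lies on a complex algebraic curve, over which we pull back $\cV$.

After a further base change, take a semistable model on which all the ideals $(Q_j^b,t^l)$ are invertible. Given $E_i$ and $j$, there is at most one $l$ such that $Q_j^b$ and $t^l$ have the same order along $E_i$. For every other $l$, the ratio $q_j^b/|t|^l$ tends to $0$, or to $\infty$, along all of $E_i$. Let $V$ be a fibre over the arc, close to $E$, and identify it with $V_k$ by the trivialization. On the connected set $r^{-1}(E_i)$, the function $\log q_j/\log|t_k|$ either exceeds $b-1$ or stays in an interval of length $2/b$. So $q_j^{1/k}$ oscillates there by at most $\delta$, if $b$ is large enough.
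\end{proof}

\section{The piece with full support}\label{sec:full}
\setcounter{subsection}{-1}
\subsection{}
In this section $Y$ is a projective primitive symplectic variety, in the sense of \cite{BL22}, with $\Q$-factorial terminal singularities. Let $f\colon Y\to Z\subset\PP^{R'}$ be a Lagrangian fibration whose general fibre lies in the smooth locus, and let $A$ be the Albanese scheme of the general fibres.

\begin{theo}\label{full}
If $b_2(Y)\geq5$ and $Y$ has Picard number $b_2(Y)-2$, then $M(A)$ is abelian.
\end{theo}

\subsection{Deformations}\label{BL}
We recall some results of Bakker and Lehn \cite[Theorem 1.1, \S\S4--6]{BL22}. Let $\Lambda$ be the lattice $H^2(Y,\mathbb Z)$ modulo torsion, and let $\Omega$ be its period domain, which is simply connected. Small deformations of $Y$ are locally trivial, and the Kuranishi space is an open subset of $\Omega$. The functorial resolutions of its fibres form a smooth family of K\"ahler manifolds; we write $V_0$ for the resolution of $Y$. Let $\mathfrak M$ be the component of the marked moduli space which contains $Y$. Since $b_2\geq5$, its monodromy group has finite index in $\mathrm O(\Lambda)$. The period map $\mathfrak M\to\Omega$ is surjective, it is injective over very general points, and its fibres consist of bimeromorphic varieties.

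\begin{lemm}\label{transport}
Let $\cV\to S$ be the resolution of a polarized algebraic family of varieties in $\mathfrak M$, over a smooth base. Parallel transport between the groups $H^*(\cV_s)$ is $\sP$-equivariant. If $S$ is a curve, the same holds for the nearby cohomology of a semistable model, with the action of \S\textbf{\ref{nearby}}.
\end{lemm}
\begin{proof}
Let $\Gamma\subset\GL(H^*(V_0))$ be the group of monodromy operators of resolutions of locally trivial families. We claim that $\Gamma\to\mathrm O(\Lambda)$ has finite kernel. The automorphisms of a variety in $\mathfrak M$ which act trivially on $H^2$ form a finite group, and they extend to its Kuranishi family. So the bases of the cohomology of the resolution, modulo this group, form a locally constant sheaf on $\mathfrak M$. Two local sections of $\mathfrak M\to\Omega$ agree on an open set containing the very general points, and such a set meets every ball in a connected set. Hence the sheaf descends to $\Omega$. It is therefore constant, which proves the claim.

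So a subgroup of finite index of $\Gamma$ is an arithmetic subgroup of $\Spin(\Lambda_\Q)$. This group has real rank at least $2$. By Margulis' superrigidity theorem \cite[Ch.~VIII]{Mar91}, the action on $H^*(V_0)$ agrees with an algebraic representation on a subgroup of finite index.

After a finite \'etale cover of $S$ we have the Kuga--Satake abelian scheme of the primitive second cohomology. The monodromy on its $H^1$ comes from a faithful representation of the corresponding spin group. Let $\mathcal M$ be the motive over $S$ with fibres $H^*(\cV_s)$. By the above, there is a tensor construction $\mathcal N$ on this $H^1$ whose local system surjects onto that of $\mathcal M$. Hence
\[
\mathcal N\otimes H^0(S,\mathcal N^\vee\otimes\mathcal M)\longrightarrow\mathcal M
\]
is a surjection of motives. The second factor is constant. The group $\sP$ acts trivially on the fibres of $\mathcal N$, and also on its nearby cycles by Lemma \ref{H1}. The lemma follows.
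\end{proof}

\begin{lemm}\label{sequence}
There are data as in \S\textbf{\ref{setup}}, with $\cV$ as in Lemma \ref{transport}, such that $f_k$ is the composition $V_k\cong V_0\to Z$ and the isomorphisms $H^*(V_k)\cong H^*(V_0)$ are $\sP$-equivariant.
\end{lemm}
\begin{proof}
The class $e=[f^*\omega']$ is isotropic. Choose a rational ample class $\kappa$ with $(\kappa,e)=1$, and put $e^*=\kappa-\frac12\kappa^2e$. The transcendental lattice has rank $2$, so the period of $Y$ can be written $\sigma_0=h+i\lambda v$, with $h,v$ rational and orthogonal, and $\lambda>0$. For $z$ orthogonal to $e$ and $e^*$, put
\[
\sigma(z)=e^*+z-\tfrac12z^2e .
\]
The Eichler transvection $T_k$ along $kh$ fixes $e$, and sends $\sigma(z)$ to $\sigma(z+kh)$ and $h$ to $-H_k$, where $H_k=kh^2e-h$. We let $k$ run through the integers for which $T_k$ is a monodromy operator.

\emph{The degeneration.} The varieties in $\mathfrak M$ with very general period in $h^\perp$ are polarized by a multiple of $h$. So they lie in an algebraic family which dominates a neat arithmetic quotient of the period domain of $h^\perp$. In a toroidal compactification whose fan contains the ray of $v$, the periods $\sigma(\tau v)$ converge, as $\operatorname{Im}\tau\to\infty$, to a smooth point of a boundary divisor. Choose a very general algebraic curve through this point, and lift it to the base of the family. We obtain a family $\mathcal Y\to S$ over a curve, with very general Picard number one, whose periods near a puncture are $\sigma(\tau v+O(t))$. Here $t=e^{ic\tau}$ is a local parameter and $c>0$. Let $\cV$ be its resolution.

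\emph{The sequence.} Put $\tau=ik\lambda+\zeta$, with $\zeta$ in a small disc, and apply $k^{-1}T_k$ to the period. Up to an exponentially small error, the result is
\[
\sigma_k(\zeta)=\sigma_0+\frac{e^*+\zeta v}{k}-\Bigl(\zeta(\sigma_0,v)+\frac{\zeta^2v^2}{2k}\Bigr)e .
\]
This lies in the Kuranishi space of $Y$. Choose a very general $\zeta_k=O(1/k)$. Let $t_k$ be the corresponding point of $S$, and let $Y_k$ be the deformation of $Y$ with period $\sigma_k=\sigma_k(\zeta_k)$. By \S\textbf{\ref{BL}}, $Y_k$ and $\mathcal Y_{t_k}$ are birational. They are minimal models of Picard number one, so they are isomorphic, and $H_k$ is ample. Let $V_k$ be their resolution. Since $\sigma_k-\sigma_0=O(1/k)$, a smooth trivialization of the resolved Kuranishi family gives (a).

\emph{Equivariance.} The set $U$ of those $\zeta$ at which $H_k$ is ample is open with countable complement, hence connected. For $0\leq s\leq1$, the equation $(\sigma_k(\zeta),\kappa+se)=0$ has a solution $\zeta(s)=O(1/k)$, which is continuous and injective in $s$. So $\zeta(s)\in U$ for some rational $s$. We join $Y_k$ to this point by a family polarized by $H_k$, and this point to $Y$ by a family polarized by $\kappa+se$. Polarized families are locally induced from algebraic ones, so Lemma \ref{transport} applies.

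\emph{Conditions \textup{(b)} and \textup{(c)}.} Let $D$ be an exceptional divisor of the functorial resolutions such that $-D$ is relatively ample. Take $\kappa_0$ in the class $\kappa-\epsilon D$, for a small $\epsilon>0$, and extend it to K\"ahler forms $\kappa_k$. For $b$ large and divisible, the systems $|bH_k|$ and $|bH_k-D|$ come from morphisms of $\cV$ to projective spaces. Embed $\cV$ by their product, so that $\omega=\omega_1+\omega_2$.

Since $Y_k$ has Picard number one, a curve $\Sigma\subset V_k$ satisfies $\alpha\cdot\Sigma=(\alpha,H_k)(H_k\cdot\Sigma)/h^2$ for all $\alpha\in\Lambda$. Thus $e\cdot\Sigma=0$ and $\kappa\cdot\Sigma=kH_k\cdot\Sigma$. As $\Area(\Sigma)\leq2(\kappa-\epsilon D)\cdot\Sigma$, we get (b).

Put $\theta_k=\omega_1/b+\epsilon\omega_2/k$. The formula for $\sigma_k$ shows that
\[
[\theta_k]=a_ke+\tfrac1k(\kappa-\epsilon D)-\bigl(1+\tfrac{\epsilon b}{k}\bigr)\operatorname{Re}\sigma_k+O(k^{-2}),\qquad a_k=O(k).
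\]
Represent this class by $a_kf_k^*\omega'+\kappa_k'/k-(1+\epsilon b/k)\operatorname{Re}\sigma_k$, where $\sigma_k$ now denotes the holomorphic form and $\kappa_k'\to\kappa_0$. The $(0,2)$-part of this form is $\bar\partial$-exact and bounded in $C^\infty$. Adding $d\gamma_k$, with $\gamma_k$ bounded in $C^\infty$, we get a real $(1,1)$-form. Write it as $\theta_k+dd^c\varphi_k$ with $\min\varphi_k=0$. Since $\sigma_k$ vanishes on curves, this is the identity in (c).

Moreover $dd^c(-\varphi_k/k)\geq-C\kappa_k$, so $\int\varphi_k\kappa_k^N\leq Ck$. Hence $\{\varphi_k\leq Ck\}$ carries half the mass of $(\sigma_k\bar\sigma_k)^{N/2}$. Up to a scalar, $\sigma_k$ is the restriction of an algebraic relative form on $\cV$. By \L ojasiewicz this measure is therefore at most $e^{Ck}\omega^N$, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Let $\mathcal K$ be the direct image of $\C$ under $V_0\to Z$. Triangulate $Z$ so that $\mathcal K$ is constructible. For a simplex $\tau$, let $U_\tau$ be its open star and $B_\tau\subset U_\tau$ its closed dual block. Apply Theorem \ref{loc} to the data of Lemma \ref{sequence}, with $\varepsilon$ smaller than all the distances from $B_\tau$ to $Z\setminus U_\tau$. Identify $V$, $V_k$ and $V_0$, and write $f$ for the map to $Z$. By the two lemmas, the three actions of $\sP$ on their cohomology agree.

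Let $E_\tau$ be the union of those $E_i$ for which $r^{-1}(E_i)$ meets $f^{-1}(B_\tau)$. Then $f^{-1}(B_\tau)\subset r^{-1}(E_\tau)\subset f^{-1}(U_\tau)$. We get maps of diagrams indexed by the simplices,
\[
R\Gamma(U_\tau,\mathcal K)\xrightarrow{\ a\ }R\Gamma(r^{-1}(E_\tau),\C)\xrightarrow{\ b\ }R\Gamma(B_\tau,\mathcal K),
\]
and $ba$ is a quasi-isomorphism. The derived category of such diagrams is that of the complexes on $Z$ which are constructible for the triangulation, and the first diagram corresponds to $\mathcal K$. So each $g\in\sP(\C)$ defines an endomorphism $\tilde g=(ba)^{-1}bga$ of $\mathcal K$. The three diagrams receive compatible maps from the constant diagram $R\Gamma(V,\C)$, and the middle map commutes with $g$. Hence $\tilde g$ induces $g$ on $H^*(V,\C)$.

Over a general point of $Z$, the map $\tilde g$ is a ring endomorphism of the cohomology of a torus. By Lemma \ref{H1} it is the identity in degree one, so it is the identity. Therefore $\tilde g$ is the identity on the summands with strict support $Z$ of the perverse cohomology sheaves of $\mathcal K$. The cohomology of these summands is the motive $M(A)$, a summand of the graded object of $H^*(V_0)$ for the perverse filtration. So $g$ acts trivially on $M(A)$.
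\end{proof}

\section{The supports of a Lagrangian fibration}\label{sec:supp}
\setcounter{subsection}{-1}
\subsection{}
Let $X$ be a hyperk\"ahler variety of dimension $2n$, with symplectic form $\sigma$ and a K\"ahler form $\kappa$ in an ample class. Let $f\colon X\to B$ be a Lagrangian fibration. All components of its fibres are Lagrangian \cite{Mat00}, and $R^1f_*\cO_X\cong\Omega_B^{[1]}$ \cite{Mat05,Ou19}.

Consider a support of the decomposition theorem for $Rf_*\Q$. Let $Z$ be its normalization, and put $m=\dim Z$ and $d=n-m$. Let $p\colon N\to X$ be the disjoint union of the functorial resolutions of those components of its preimage which dominate it. Let $N\to Z_1\to Z$ be the Stein factorization. For $b$ in a small dense open set $Z^\circ\subset Z$, put $F=f^{-1}(b)$. Let $J$ be the set of components of $F$, and let $H$ be the image of $H^1(F)\to H^1(N_b)$. The spaces $H$ form a polarized variation of Hodge structures of weight one. So they are the $H^1$ of an abelian scheme $A\to Z^\circ$.

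\begin{prop}\label{support}
\begin{enumerate}[label=\textup{(\alph*)}]
\item The relative dimension of $A$ is $m$.
\item There is a local system $0\neq L\subset\Q^J$ such that the summands with the given strict support contribute $M(A,L)(-d)$ to the motive of $X$.
\item If $m>0$, a smooth projective model of $A$ carries a $2$-form $\sigma_A$ for which $A\to Z^\circ$ is a Lagrangian fibration. It is the image of $\sigma$ under an algebraic correspondence.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v$ be a vertical holomorphic vector field near $F$. It lifts to $N_b$. For $\xi\in H^{1,0}$, the function $\xi(v)$ is constant on each component of $N_b$. This constant can be computed by averaging a closed form which represents $\xi$ near $F$ along any real orbit of $v$. As $F$ is connected, the constant does not depend on the component.

For a tangent vector $\nu\in T_bZ$, contracting $p^*\sigma$ with a lift of $\nu$ gives a holomorphic $1$-form $\alpha(\nu)$ on $N_b$. It lies in $H^{1,0}$. Indeed, $\sigma$ has a smooth primitive near $F$. This primitive defines a class in $H^1$ of each nearby fibre, and $\alpha(\nu)$ is the derivative of that class. If $v_g$ is the Hamiltonian field of a function $g$ on $B$, then $\alpha(\nu)(v_g)=\pm\nu(g)$. So $\alpha$ is injective, and $\dim H\geq2m$.

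The map $\Omega_B^{[1]}\to R^1f_*\cO_X$ given by $dg\mapsto[\iota_{v_g}\kappa]$ is an injection between isomorphic coherent sheaves on a projective variety. So it is bijective. Hence for $0\neq\xi\in H^{1,0}$ there is a vertical field $v$ with $\bar\xi=[\iota_v\kappa]$. Then $\xi(v)$ is proportional to $\int_{N_b}\xi\wedge\bar\xi\wedge\kappa^{n-1}\neq0$. So the contractions $\iota_v$ and their conjugates are derivations of $H^*(N_b,\C)$ which span all linear forms on $H_\C$.

Let $X'$ be the preimage of a general slice through $b$, transversal to the support. It is smooth of dimension $n+d$. The stalk at $b$ of our summands is the image of $H^*_F(X')\to H^*(F)$ \cite{dCM05}. By weights, it is isomorphic to the image $I$ of
\[
p^*p_*\colon H^{*-2d}(N_b)\to H^*(X')\to H^*(N_b).
\]
The degrees of $I$ lie in $[2d,2n]$. It is stable under multiplication by $H$. Computing in Dolbeault cohomology, we see that $I_\C$ is also stable under the contractions.

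Let $I'\subset I_\C$ be a nonzero graded subspace with these two stability properties, and let $0\neq x\in I'$ have minimal degree. The contractions kill $x$, so they recover $x$ from $x\cdot\det H$. Hence $x\cdot\det H\neq0$. It follows that $\dim H=2m$, which is (a), and that $I'$ is nonzero in degree $2n$.

A multiple of the Albanese map gives a morphism $q\colon N\to A\times_ZZ_1$ over $Z^\circ$. It sends the fields $v$ to invariant fields. The kernel of $q_*\colon I\to H^*(A_b)^J$ has both stability properties and vanishes in degree $2n$, so it is zero. Dually, $p^*p_*q^*$ maps onto $I$. Thus $I$ is isomorphic to the image of the endomorphism $q_*p^*p_*q^*$ of $\Q^J\otimes H^*(A_b)$. This endomorphism preserves degrees and commutes with $H$, so
\begin{equation}\label{Q}
q_*p^*p_*q^*=Q\otimes\mathrm{id}
\end{equation}
for an endomorphism $Q$ of the local system $\Q^J$. Let $L$ be its image. All these maps are motivic over $Z^\circ$, and (b) follows by taking intermediate extensions.

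Finally, let $\sigma_A$ be the direct image of $p^*(\sigma\wedge\kappa^d)$ on a smooth projective model of $A$. Integration along the fibres shows that $\sigma_A$ vanishes on $A_b$ and induces a nonzero constant multiple of the isomorphism $\alpha\colon T_bZ\to H^{1,0}$. This proves (c). It also shows that $q^*\sigma_A^m$ is a nonzero constant multiple of $p^*\sigma^m$.
\end{proof}

\subsection{Local monodromy}\label{beta}
Assume from now on that $m>0$. Let $D$ be a prime divisor on $Z$, or on a finite normal cover of $Z$, with local equation $z$. Let $\beta_D$ be the supremum of those $c$ for which $|z|^{-2c}$ is integrable, near a general point of $D$, against the direct image of $(\sigma_A\bar\sigma_A)^m$. In a finite cover, $\beta_D$ is multiplied by the ramification index.

After extracting a root of $z$, the scheme $A$ extends to a semiabelian scheme near a general point of $D$. The Hodge norms of a frame of its Lie algebra, and of the dual frame, grow at most logarithmically. So, in such a frame and in local coordinates $(z,w_1,\dots,w_{m-1})$,
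\begin{equation}\label{det}
\det\alpha=z^{\beta_D-1}\cdot\text{unit}.
\end{equation}
Since the total volume is finite, $\beta_D>0$.

\begin{lemm}\label{eigen}
If the monodromy of $L$ around $D\subset Z$ has an eigenvalue of order $j$, then $j\beta_D\leq1$. In particular, $\beta_D\leq1$.
\end{lemm}
\begin{proof}
Let $\bar A_1\to Z_1$ be a smooth projective model of $A\times_ZZ_1$. Blow up $N$ so that $q\colon N\to\bar A_1$ is a morphism. Work over a small open subset of $B$, and let $\xi$ be a holomorphic $2m$-form on $\bar A_1$. Then $p_*q^*\xi\in H^d(\Omega_X^{d+2m})$. Since $\sigma^m\colon\Omega_X^d\to\Omega_X^{d+2m}$ is an isomorphism, we can write $p_*q^*\xi=\sigma^m\wedge\chi$ with $\chi\in H^d(\Omega_X^d)$. By the projection formula, $q_*p^*p_*q^*\xi$ is a constant multiple of $(q_*p^*\chi)\,\sigma_A^m$, and $q_*p^*\chi$ is a holomorphic function.

Write $\xi=h\sigma_A^m$. Over $Z^\circ$ we view $h$ as a section of $\Q^J\otimes\cO$. There the four operations can be computed fibre by fibre, so \eqref{Q} gives $q_*p^*p_*q^*\xi=Q(h)\sigma_A^m$. Thus $Q(h)$ is locally bounded whenever $h\sigma_A^m$ is holomorphic.

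As $L$ is rational, $e^{2\pi i/j}$ is an eigenvalue. Choose an eigenvector $x\in\C^J$ for it with $Q(x)\neq0$. Then $h=z^{-1/j}x$ is single valued and $Q(h)$ is unbounded. If $1/j<\beta_D$, the form $h\sigma_A^m$ is square integrable, hence holomorphic. This is a contradiction.
\end{proof}

\begin{prop}\label{model}
Let $Z'\to Z$ be a finite normal cover such that $\beta_D\leq1$ for every prime divisor $D\subset Z'$. Then, over a dense open subset, $A_{Z'}$ agrees with a Lagrangian fibration $Y\to Z'$, where $Y$ is a projective variety with terminal singularities on which $\sigma_A$ is symplectic.
\end{prop}
\begin{proof}
We first show that $\sigma_A$ is nondegenerate on the identity component of the N\'eron model along each $D$. Choose the coordinates $w_i$ among the functions on $B$. Let $(v_z,v_{w_i})$ be the frame of $\Lie A$ dual to $(\alpha(\partial_z),\alpha(\partial_{w_i}))$.

Up to sign, $v_{w_i}$ is induced by a Hamiltonian field on $X$, which is bounded. So $|\xi(v_{w_i})|^2\leq C\int_{N_b}i\xi\wedge\bar\xi\wedge\kappa^{n-1}$ for $\xi\in H^{1,0}$. Thus $v_{w_i}$ has bounded Hodge norm, and it is regular on the semiabelian scheme of \S\textbf{\ref{beta}}. The forms $\alpha(\partial_{w_i})$ are regular there too, because $\sigma_A$ is. By Cramer's rule, \eqref{det} and $\beta_D\leq1$, so is $v_z$. The Lie algebra of the N\'eron model consists of the Galois invariant sections of that of the semiabelian scheme \cite{Edi92}. So it contains $v_z$ and the $v_{w_i}$. The form $\sigma_A^m$ takes a nonzero constant value on these fields together with $\partial_z$ and the $\partial_{w_i}$, and the assertion follows.

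Take a smooth projective model of $A_{Z'}$ which contains these identity components over the generic points of all $D$. Its canonical divisor $\dv(\sigma_A^m)$ is effective and vertical. Over each prime divisor of $Z'$ there is a prime divisor which is not among its components. So it is very exceptional over $Z'$, and a minimal model program over $Z'$ contracts it \cite[Theorem 1.8]{Bir12}. The result is $Y$.
\end{proof}

\section{Commuting inertia groups}\label{sec:comm}
\setcounter{subsection}{-1}
\subsection{}\label{family}
The cover which trivializes $L$ need not satisfy the hypothesis of Proposition \ref{model}. For instance, Lemma \ref{eigen} allows eigenvalues of orders $2$ and $3$ along a divisor with $\beta_D=1/3$. We shall separate such eigenvalues by letting $X$ degenerate.

Suppose that $f\colon X\to B$ is the geometric generic fibre of a family over a curve $S$, with nonconstant periods, and that its rational transcendental lattice $T$ is isotropic of rank $3$. Then $S$ dominates a modular curve. The objects of \S\textbf{\ref{sec:supp}} spread out after replacing $S$ by a finite cover of an open subset, and we make such replacements freely. Let $\bar S=S\cup\{0\}$ be an affine curve, where $0$ lies over a cusp, and let $t$ be a local parameter at $0$.

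Let $G$ be the monodromy group of $L$, and let $\tilde Z\to Z$ be the corresponding Galois cover.

\begin{prop}\label{commute}
The inertia groups of the divisors of $\tilde Z$ which lie over divisors with $\beta_D\leq1/3$ generate an abelian normal subgroup of $G$.
\end{prop}

\subsection{Corners}\label{corners}
Consider a pair of dimension $m+1$, projective with connected fibres over $\bar S$. On a log resolution, call \emph{branch} a component with coefficient one in the crepant pull-back of the boundary. A \emph{corner} is a point lying on $m+1$ branches, and an \emph{edge} is an irreducible curve lying on $m$ branches.

Suppose that the pair is log canonical with effective boundary, that its log canonical divisor is $\Q$-linearly trivial, and that it has a corner over $0$. Then, near the fibre over $0$, every branch contains a corner, and any two corners are joined by a chain of edges, each of which is a $\PP^1$ with exactly two corners. For dlt models this is \cite[Theorem 4.40]{Kol13}. It passes to log resolutions by \cite[Proposition 11]{dFKX17}.

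\subsection{}
Let $\mathcal A^*$ be the Baily--Borel compactification of the moduli space of abelian varieties with the polarization type of $A$. Let $\cW\to\bar S$ be a smooth projective model of a resolution of $Z$, on which the classifying map extends to $\phi\colon\cW\to\mathcal A^*\times\bar S$. We assume that the complement of the family $Z^\circ$ is a simple normal crossing divisor.

View $\eta=\sigma_A^m\wedge dt/t$ as a top form on $\cW$ with values in the Hodge line bundle. Let $\Theta$ be a general Siegel modular form of large and divisible weight $w$. Then $\eta^w/\Theta$ is a rational pluricanonical form, and we write
\[
-\tfrac1w\dv(\eta^w/\Theta)=\Delta+\Lambda,\qquad\Lambda=\tfrac1w\phi^*\dv\Theta .
\]
So $K_\cW+\Delta+\Lambda\sim_\Q0$. The horizontal coefficients of $\Delta$ are less than $1$, and that of a divisor $D\subset Z$ is $1-\beta_D\geq0$. After a base change, and after multiplying $\sigma$ by a power of $t$, we may assume that the largest coefficient over $0$ is $1$. Write $\Delta=\Delta^{=1}+\Delta^{<1}$.

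\begin{lemm}\label{complement}
After blowing up a corner of $\Delta$, there is a $\Q$-divisor $\Gamma$ with
\[
2(K_\cW+\Gamma)\sim0,\qquad\Gamma\geq\Delta^{=1}+\tfrac12\lfloor3\Delta^{<1}\rfloor,
\]
which is equal to $\Delta+\Lambda$ near the exceptional divisor.
\end{lemm}
\begin{proof}
By Proposition \ref{support}.(c), $\sigma_A$ is the image of $\sigma$ under a flat map $j$ from $T$ to the cohomology of a smooth projective model of $A$. The polynomial $\int j(x)^{2m}$ is invariant under $\SO(T)$, so it is a multiple of $(x,x)^m$. Hence, for some $c\in\Q$,
\[
\int(\sigma_A\bar\sigma_A)^m\asymp(\sigma,\bar\sigma)^m\asymp|t|^{c}\,\bigl|\log|t|\bigr|^{2m}.
\]

We compute this integral on $\cW$. Let $x$ be a point over $0$, near which $\Delta=\sum\delta_i\{z_i=0\}$. The measure is $\prod|z_i|^{-2\delta_i}|dz/d\log t|^2$ times the squared Hodge norm of a local generator. This factor is bounded below, and it is $O((\sum|\log|z_i||)^{a})$, where $a\leq m$ is the toric rank at $\phi(x)$. If $x$ lies on $b\geq1$ branches, a neighbourhood of $x$ contributes $O(|\log|t||^{a+b-1})$. If it lies on none, the contribution tends to $0$. The total is bounded below. Therefore $c=0$, and there is a point $x$ with $a=m$ and $b=m+1$. This is a corner which maps to a zero-dimensional cusp. Blow it up, and let $E$ be the exceptional divisor. It is a branch, and it is disjoint from $\Lambda$.

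Put $M=-2K_\cW-2\Delta^{=1}-\lfloor3\Delta^{<1}\rfloor$. Then
\[
M-E\sim_\Q K_\cW+(\Delta^{=1}-E)+\{3\Delta^{<1}\}+3\Lambda .
\]
As $\Lambda$ is the pull-back of an ample divisor, $H^1(\phi_*\cO(M-E))=0$ by the Ambro--Fujino vanishing theorem \cite[Theorem 6.3]{Fuj11}. The sheaf $\phi_*\cO(M)/\phi_*\cO(M-E)$ is supported at $\phi(x)$. So every analytic section of $\cO(M)$ over a neighbourhood of $\phi(x)$ agrees along $E$ with a global section.

The stabilizer of a zero-dimensional cusp acts on the lattice of the torus through $\GL_m(\mathbb Z)$. So the constant function $1$ on Siegel space defines, near the cusp, a nowhere vanishing modular form $\vartheta$ of weight $2$. The section $\vartheta/\eta^2$ of $-2K_\cW$ has divisor $2\Delta$. Thus $2\Delta$ is integral over a neighbourhood of $\phi(x)$. Since $2\delta\geq\lfloor3\delta\rfloor$ for all $\delta\in\frac12\mathbb Z$ with $\delta<1$, we see that $\vartheta/\eta^2$ is a section of $\cO(M)$ there. It generates $\cO(M)$ along $E$. Take a global section which agrees with it on $E$, and let $2\Gamma$ be its divisor as a rational section of $-2K_\cW$.
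\end{proof}

We now pass to a minimal model. In $\Delta+\Lambda$, raise all coefficients over $0$ to $1$, and raise those of the horizontal divisors which are exceptional over $Z$ to $1-\epsilon$. The log canonical divisor of the new pair is $\Q$-linearly equivalent to the divisor that we added. Its horizontal part is exceptional over $Z$, and its vertical part omits $E$. Subtracting a small multiple of the special fibre makes the pair klt. So a minimal model program over $\bar S$ terminates \cite[Theorem 2.12]{HX13}, and it contracts exactly the divisor that we added.

We obtain a $\Q$-factorial dlt pair $(\cZ,\Xi)$, crepant birational to $(\cW,\Delta+\Lambda)$. Its generic fibre is isomorphic to $Z$ in codimension one, and $\lfloor\Xi\rfloor$ is its reduced special fibre. The transform of $\Gamma$ on $\cZ$, which we still call $\Gamma$, satisfies $\Gamma\geq\lfloor\Xi\rfloor$.

\begin{lemm}\label{lc}
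The pair $(\cZ,\Gamma)$ is log canonical near the fibre over $0$.
\end{lemm}
\begin{proof}
Otherwise, let $c\in[0,1)$ be maximal such that $(1-c)\Xi+c\Gamma$ is log canonical. Apply \S\textbf{\ref{corners}} to this boundary, on a common log resolution. One of its branches has coefficient greater than $1$ in the pull-back of $\Gamma$. Call a corner \emph{good} if all branches through it have coefficient $1$ for both $\Xi$ and $\Gamma$. There is a good corner over $E$. To get a contradiction, it suffices to show that if an edge $P\cong\PP^1$ joins a good corner $x_0$ to a corner $x_1$, then $x_1$ is good.

By adjunction, $\Gamma$ induces a divisor of degree $2$ on $P$. It is at least the divisor induced by the dlt pair $(\cZ,\lfloor\Xi\rfloor)$, which has the same branches as $(\cZ,\Xi)$. The latter divisor is effective, because $P$ either maps birationally to a stratum of this pair or is a toric curve over one of its corners. The coefficient of $\Gamma$ at $x_0$ is $1$, so its coefficient at $x_1$ is at most $1$. As $c<1$, the remaining branch through $x_1$ has coefficient $1$ for $\Xi$. As $\Gamma\geq\lfloor\Xi\rfloor$, it has coefficient $1$ for $\Gamma$ too.
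\end{proof}

\begin{proof}[Proof of Proposition \ref{commute}]
Let $\tilde\cZ$ be the normalization of $\cZ$ in $\tilde Z$, and let $\tilde\Gamma$ be the crepant pull-back of $\Gamma$. By Lemmas \ref{complement} and \ref{lc}, the coefficient of $\Gamma$ is $1$ along the special fibre and along the divisors with $\beta_D\leq1/3$. If $1/3<\beta_D\leq1/2$, it is at least $1/2$, and the ramification index is at most $2$ by Lemma \ref{eigen}. The other divisors are unramified. So $\tilde\Gamma$ is effective, and \S\textbf{\ref{corners}} applies to a $G$-equivariant log resolution of $(\tilde\cZ,\tilde\Gamma)$.

Let $g$ lie in one of our inertia groups. It fixes a branch pointwise. So it fixes a corner on this branch, and preserves each branch through that corner. This property passes along an edge from one corner to the next, so it holds at all corners. Hence the group generated by all such $g$ fixes a corner and acts diagonally on its tangent space. This action is faithful, so the group is abelian. It is normal by construction.
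\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
\setcounter{subsection}{-1}
\subsection{}
The form on $H^2(X)$ has signature $(3,b_2-3)$. If $b_2\geq7$, two applications of Meyer's theorem give a totally isotropic plane. So we assume only that such a plane exists. By \cite{Sol22}, it suffices to prove that one projective deformation of $X$ has abelian motive.

\subsection{}
Let $e$ be an isotropic class. On a very general deformation on which $e$ has type $(1,1)$, one of $\pm e$ is nef. By the SYZ theorem \cite[Theorem 1.2]{EM26}, a multiple of it defines a Lagrangian fibration. This fibration persists on the small deformations which preserve $e$ \cite{Mat16}. Choose a projective one, with ample class $\kappa$. Its deformations preserving $e$ and $\kappa$ belong to an algebraic family of Lagrangian fibrations.

By Witt's theorem, $\langle e,\kappa\rangle^\perp$ is isotropic. So it contains an isotropic subspace $T$ of signature $(2,1)$. After moving $T$ by a rational isometry, its period domain meets the periods of our family. We obtain a family over a curve $S$ as in \S\textbf{\ref{family}}.

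\subsection{}
Consider a support of the geometric generic fibre. If $m=0$, it contributes a Tate motive. Otherwise, let $G_0\subset G$ be the subgroup of Proposition \ref{commute}. For each character $\chi$ of $G_0$ which occurs in $L_\C$, put $Z_\chi=\tilde Z/\ker\chi$. The vectors fixed by the groups $\ker\chi$ span $L$. So $M(A,L)$ is a summand of a sum of copies of the motives $M(A_{Z_\chi})$.

Each $Z_\chi$ satisfies the hypothesis of Proposition \ref{model}. Indeed, over a divisor with $\beta_D\leq1/3$ an inertia group lies in $G_0$, and the ramification index is the order of $\chi$ on it. This is the order of an eigenvalue, so it is at most $1/\beta_D$ by Lemma \ref{eigen}. If $\beta_D>1/3$, all eigenvalues are $\pm1$, and the inertia group itself has order at most $1/\beta_D$.

Let $Y\to Z_\chi$ be the resulting symplectic variety. By the singular Beauville--Bogomolov decomposition \cite[Theorem 1.5]{HP19}, it has a finite quasi-\'etale cover $Y_0\times Y_1\times\dots\times Y_j$, where $Y_0$ is an abelian variety and the other factors are irreducible symplectic and terminal. Calabi--Yau factors are excluded by the symplectic form. Every line bundle on this product is an external product. So the Stein factorization of the map to $Z_\chi$ is a product of Lagrangian fibrations $Y_i\to Z_i$. Let $A_i$ be the associated abelian schemes. By \S\textbf{\ref{MA}}, the motive $M(A_{Z_\chi})$ is a summand of $\bigotimes M(A_i)$. The factor $M(A_0)$ is abelian.

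For $i\geq1$, a correspondence sends $\sigma$ to the symplectic form of $Y_i$. So it identifies $T$ with the transcendental part of $H^2(Y_i)$. Since $Y_i$ is projective and fibred, $b_2(Y_i)\geq5$.

\subsection{}
These finitely many constructions spread out over a finite cover of an open subset of $S$. Shrink it so that the decompositions by supports specialize and the Betti numbers are constant. Choose a point $s$ which lies over a CM point of the modular curve. The transcendental lattice of $X_s$ has rank $2$, and hence so has that of each $Y_{i,s}$ with $i\geq1$. Theorem \ref{full} applies to a $\Q$-factorialization of $Y_{i,s}$, and shows that $M(A_{i,s})$ is abelian. By Proposition \ref{support}, the motive of $X_s$ is abelian. Hence so is that of $X$.

Hodge classes on abelian motives are motivated, and motivated classes are absolute Hodge \cite{And96b}. This gives Corollary \ref{abs}, as well as $\MT(X)=\Gmot(X_\C)=\Gmot(X_{\bar K})$. Finally, $\mathcal G_\ell(X)^0=\MT(X)\otimes\Q_\ell$ by \cite{IZ26}. Theorem \ref{main} follows.\qed

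\end{document}
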